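\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools,esint}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diver}{div}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\cost}{cost}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\numberwithin{equation}{section}

\title{A lower bound for mixing by $BV$ vector fields\\ past the square-root threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, for every $\beta<14/27$, an incompressible flow on $\T^2$ that mixes up to a small scale $\varepsilon$ in the sense of Bressan has total variation cost at least $|\log\varepsilon|^{\beta}$. We also show that a field bounded in $BV$ cannot make the $H^{-1}$ norm of a nonzero bounded scalar decay faster than $\exp(-t^{1/\beta})$. Bressan's conjectured exponent $\beta=1$ was recently disproved, and the lower bound on the mixing scale in the literature for general $BV$ fields is of tower type. Since $14/27>1/2$, our estimate goes past the exponent suggested by orthogonality between scales, and it rules out mixing at a Gaussian rate.
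\end{abstract}

\noindent\textbf{MSC:} 35Q49; 35Q35; 76F25; 26B30.\\
\noindent\textbf{Keywords:} Continuity equation; DiPerna--Lions theory; $BV$ vector fields; Mixing; Bressan's conjecture.

\section{Introduction}

The theory of DiPerna and Lions \cite{DL} gives uniqueness in $L^\infty_tL^q_x$ for the continuity equation
\begin{equation}\label{CE}
\partial_t\rho+\diver(\rho b)=0,\qquad \diver b=0,\qquad \rho(0,\cdot)=\rho_0,
\end{equation}
when $b\in L^1_tW^{1,p}_x$ and $\frac1p+\frac1q\le1$. Ambrosio \cite{Amb} extended the endpoint $(p,q)=(1,\infty)$ to $BV$ fields. For smaller exponents, convex integration produces nonunique solutions \cite{MoSz,MoSa,BCDL}. Colombo, Colombo and Kumar \cite{CCK} pushed that method beyond the Sobolev embedding threshold, using small traveling balls to carry the mass, and asked for the exact range of well-posedness. Colombo and Sorella \cite{CS} and Huysmans \cite{Huy} have since proved uniqueness for $\frac1p+\frac{d-1}{dq}\le1$, $(p,q)\ne(d,1)$, which matches the examples of \cite{BCK}.

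The quantitative theory at the endpoint $p=1$ is far less complete. Its central problem is due to Bressan \cite{Bre}. On $\T^2=\mathbb R^2/\mathbb Z^2$, set
\[
\cost(b)\coloneqq\int_0^T|Db(t,\cdot)|(\T^2)\,dt .
\]
One says that $b$ \emph{mixes up to scale $\varepsilon$} if the image of $\{0<x_2<1/2\}$ under the flow at time $T$ occupies between one third and two thirds of every disc of radius $\varepsilon$. Bressan conjectured that this forces $\cost(b)\ge c|\log\varepsilon|$.

Crippa and De Lellis \cite{CDL} proved the analogous bound with an $L^p$ norm of $\nabla b$, $p>1$. See \cite{Seis,IKX} for negative Sobolev norms and \cite{ACM,YZ} for sharpness. The bound also holds with a Hardy space norm \cite{HSSS}, and Cooperman \cite{Coo} proved the conjecture for fields that are shears at each time. In general it is false: Bou-Rabee and Cooperman \cite{BRC} recently constructed flows that mix superexponentially, and left the optimal rate open. In the other direction, Huysmans and Said \cite{HS} quantified Ambrosio's argument and bounded the mixing scale from below by the reciprocal of a tower of exponentials.

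Our main result says that a flow of cost $n^\beta$, with $\beta<14/27$, sends almost no energy to frequencies above $e^n$.

\begin{thm}\label{thm_main}
Let $0<\beta<14/27$, $\rho_0\in L^\infty(\T^2)$ and $\kappa>0$. There exists $n_0=n_0(\beta,\rho_0,\kappa)$ such that, if $n\ge n_0$ and $b\in L^1((0,T),BV(\T^2;\mathbb R^2))$ is divergence-free with $\cost(b)\le n^\beta$, then the bounded solution of \eqref{CE} satisfies
\[
\sum_{|k|\ge e^n}|\hat\rho(T,k)|^2\le\kappa .
\]
\end{thm}

\begin{cor}\label{cor_main}
Let $0<\beta<14/27$, and let $b\in L^1((0,T),BV(\T^2;\mathbb R^2))$ be divergence-free.
\begin{itemize}
\item[(i)] If $b$ mixes up to scale $\varepsilon\le\varepsilon_0(\beta)$, then $\cost(b)\ge|\log\varepsilon|^\beta$.
\item[(ii)] For every nonzero $\rho_0\in L^\infty(\T^2)$ we have $\|\rho(T,\cdot)\|_{H^{-1}}\ge c(\beta,\rho_0)\exp\big(-\cost(b)^{1/\beta}\big)$.
\end{itemize}
\end{cor}

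The point of the number $14/27$ is that it exceeds $1/2$. Heuristically, if a cost $K$ is shared among $n$ scales, then at a typical scale the flow is a shear of size $K$ with a transversal perturbation of size $K/n$. The matrix $\left(\begin{smallmatrix}0&K\\K/n&0\end{smallmatrix}\right)$ has eigenvalues $\pm K/\sqrt n$, so a single scale presents no obstruction to mixing once $K\gg\sqrt n$. This square-root threshold corresponds to the rate $e^{-ct^2}$ for fields bounded in $BV$. Corollary \ref{cor_main} shows that this rate cannot be attained.

We do not determine the optimal exponent, and we do not expect it to be $14/27$. The proof uses the embedding $W^{1,1}\hookrightarrow L^2$, and we do not know whether the exponent also exceeds $1/2$ in higher dimensions.

\paragraph{Outline of the proof.}
Call a particle \emph{red} if it starts outside a given open set, and call $\int_U|\nabla b|$ the \emph{strain} of a space-time set $U$. Suppose that the cost is $K=n^\beta$ and that red particles nevertheless invade the image of the open set down to scale $e^{-n}$.

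We first discard a few red particles, chosen by a minimization problem. On a suitable block of $m$ scales, the strain of any set is then bounded by about $K$ times the red mass that visits it. Thus a region cannot be strained before red particles reach it.

Conversely, a region with little strain can be entered only by a mechanism like the traveling balls of \cite{BCDL,CCK}, which spends $\sqrt M$ to carry a mass $M$. This is too expensive. Playing the two facts against each other, we show that the invasion must advance as a Lipschitz front, ahead of which the fluid is almost at rest.

The layers at different distances from the front are disjoint, so one of them has strain at most $K/m$. This is the gain over the square-root threshold. Only a small red mass can cross that layer, and so the strain at the front is small. A smaller strain lets even less red mass keep up with the front. Iterating this estimate, we find that the front could not have moved.

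Several ingredients have antecedents. The pigeonhole argument on $\|\nabla b*\varphi_s\|_{L^1}$ is used in \cite{HS}; we need a version that also controls oscillations in time. Tracking the geometry of the unmixed region is in the spirit of \cite{Coo}. The Sobolev gain for small masses also underlies \cite{Huy}. Lemma \ref{lem-rank} is a quantitative relative of Alberti's rank-one theorem \cite{Alb}. Its proof uses ellipticity, as in \cite{DPR}, through Bojarski's treatment of the Beltrami equation \cite{Boj}.

Section \ref{sec-inv} reduces the results to a statement about open sets and fixes the parameters. Section \ref{sec-lem} contains four general lemmas. We construct the front in Section \ref{sec-front} and reach the contradiction in Section \ref{sec-est}.

\section{The invasion theorem}\label{sec-inv}

\begin{thm}\label{thm_inv}
Let $1/2<\beta<14/27$, $\kappa\in(0,1)$, and let $\Omega\subset\T^2$ be open. There exists $n_0$ with the following property. If $n\ge n_0$ and $b$ is a smooth divergence-free field on $[0,1]\times\T^2$, with flow $X_t$ and $\cost(b)\le n^\beta$, then for some $r\in[e^{-n},1/4]$
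\begin{equation}\label{eq-inv}
\big|\{z:\ |B_r(z)\setminus X_1(\Omega)|\le\kappa|B_r|\}\big|\ge|\Omega|-\kappa .
\end{equation}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm_main}]
We may assume $T=1$ and $\beta>1/2$. Mollifying $b$ does not increase its cost. By the uniqueness of bounded solutions \cite{Amb}, the corresponding solutions at time $1$ converge weakly in $L^2$ to $\rho(1,\cdot)$. Hence we may assume that $b$ is smooth. The solution operator is linear and unitary on $L^2$, so it suffices to treat $\rho_0=\mathbf 1_\Omega$ with $\Omega$ open.

Let $f=\mathbf 1_{X_1(\Omega)}$ and $f_r(z)=\fint_{B_r(z)}f$. By \eqref{eq-inv}, $\|f_r\|_2^2\ge\|f\|_2^2-3\kappa$. The Fourier multiplier of $f\mapsto f_r$ has modulus at most $1$, and at most $1-c$ for $|k|\ge1/r$. Therefore $\sum_{|k|\ge e^n}|\hat f(k)|^2\le C\kappa$, and $\kappa$ was arbitrary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor_main}]
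For (i), take $\rho_0=\pm1$ on the two halves of the torus, and let $\rho_\varepsilon$ be the average of $\rho(T,\cdot)$ on discs of radius $\varepsilon$. Then $\|\rho(T,\cdot)-\rho_\varepsilon\|_2\ge2/3$. Let $n=\frac12|\log\varepsilon|$ and $\beta<\beta'<14/27$. If $\cost(b)\le n^{\beta'}$, Theorem \ref{thm_main} with $\kappa=1/100$ bounds the same norm by $C\varepsilon e^n+1/5$, which is absurd for small $\varepsilon$.

For (ii), the $L^2$ norm is conserved \cite{Amb}. Apply Theorem \ref{thm_main} with $\kappa=\|\rho_0\|_2^2/2$ and $n=\max\{n_0,\cost(b)^{1/\beta}\}$.
\end{proof}

\paragraph{Parameters and notation.} From now on $b$ is as in Theorem \ref{thm_inv} and $n$ is large. Put
\[
K=n^\beta,\quad \chi=\frac Kn,\quad \Lambda=K\chi,\quad \alpha=\frac{14-27\beta}{11},\quad m=\lceil\Lambda^5n^{4\alpha}\rceil,\quad \theta=\Lambda^{-2}n^{-2\alpha}.
\]
Then $\Lambda\ge1$ and $K=\Lambda^{14}n^{11\alpha}$, so that
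\begin{equation}\label{eq-par}
m\chi\le K(m\chi)^2\le4n^{-\alpha}\theta,\qquad K\chi/m\le\theta^2,\qquad K^2\chi^2\theta=n^{-2\alpha}.
\end{equation}
Let $N\in[n^{20},2n^{20})$ be a power of $2$, and set
\[
\ell=\frac1{\log n},\qquad k_*=\lceil1/\alpha\rceil,\qquad \lambda=N^{-k_*-6},\qquad \eta=\lambda^{10},\qquad R_j=\eta^{3j}.
\]
Constants $c,C$ depend at most on $\beta$. \emph{We write $f\lesssim g$ when $f\le(\log n)^Cg$.} A quantity of size $O(n^{-5})$ is called negligible. We fix an even mollifier $\varphi\ge0$, supported in $B_1$ and positive on $\overline B_{1/2}$. Convolutions are in space unless we say otherwise.

A \emph{particle} is a trajectory of the flow, and sets of particles are measured by the area they occupy. The strain measure is $\mu=|\nabla b|\,dx\,dt$, and $D_t=\partial_t+b\cdot\nabla$. For a space-time set $U$, we denote by $U^s$ its open $s$-neighborhood in the space variable. If $\cR$ is a set of particles, $\cR(U)$ consists of those that meet $U$. Since the flow preserves area, the inequalities of Minkowski and Chebyshev give, for $w\ge0$ and $q\in\{1,2\}$,
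\begin{equation}\label{eq-cheb}
\Big|\Big\{z:\int w(t,X_t(z))\,dt>s\Big\}\Big|\le\Big(\frac1s\int\|w(t,\cdot)\|_{L^q}\,dt\Big)^q .
\end{equation}

\section{The fundamental lemmas}\label{sec-lem}

\paragraph{Almost monotone functions.} A function whose gradient nearly lies in a cone is controlled by its restriction to one segment.

\begin{lem}\label{lem-mono}
Let $f$ be $C^1$ on $[-3,3]^2$ and satisfy $|\partial_1f|\le\partial_2f+g$, where $g\ge0$. Let $M=\max_{|y|\le3}|f(0,y)|$. Then
\begin{align}
\int_{[-1,1]^2}|\nabla f|&\le C\int_{-3}^3|\partial_2f(0,y)|\,dy+C\int_{[-3,3]^2}g,\label{eq-monoA}\\
\|(|f|-M)_+\|_{L^2([-1,1]^2)}&\le C\int_{[-3,3]^2}g.\label{eq-monoB}
\end{align}
\end{lem}
\begin{proof}
Let $\zeta=\min\{1,(3-|x|-|y|)_+\}$ and $I(x)=\int\zeta\,\partial_2f\,dy=-\int f\,\partial_2\zeta\,dy$. For $x>0$ we have $\partial_1\zeta=-|\partial_2\zeta|$, so
\[
I'(x)=\int(\partial_1\zeta\,\partial_2f-\partial_2\zeta\,\partial_1f)\,dy\le\int g(x,y)\,dy .
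\]
Together with the symmetric estimate for $x<0$, this gives $I(x)\le I(0)+\int g$. Since $|\nabla f|\le2\partial_2f+3g$, we obtain \eqref{eq-monoA}.

The same computation applies to the Lipschitz functions $(f-M)_+$ and $-(-f-M)_+$. They satisfy the same differential inequality and vanish on $\{x=0\}$. Thus \eqref{eq-monoB} follows from the Sobolev--Poincar\'e inequality.
\end{proof}

We will use Lemma \ref{lem-mono} after affine changes of variables. For a unit vector $\nu$ put $H_\nu(\xi)=|\xi|-\nu\cdot\xi$. For each fixed $\Theta>0$,
\begin{equation}\label{eq-cone}
|\nu_1|\le\tfrac\Theta2|\nu_2|\quad\Longrightarrow\quad|\xi_1|\le\Theta\sgn(\nu_2)\,\xi_2+C_\Theta H_\nu(\xi)\quad\text{for all }\xi\in\mathbb R^2 .
\end{equation}
Indeed, for unit vectors $\xi$ close to $\nu$ the last term is not needed, and for the others $H_\nu(\xi)$ is bounded below.

\paragraph{Discarding red particles.} For a compact set $\cR\subset\T^2$, let
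$\cN_i[\cR]=\{(t,z):\dist(z,X_t(\cR))<R_{im}\}$.

\begin{lem}\label{lem-red}
There are compact sets $\T^2\setminus\Omega=\cR_1\supset\cR_2\supset\cdots$ such that $|\cR_1\setminus\cR_i|\le\ell$ and, with $\cN_i=\cN_i[\cR_i]$,
\[
\mu(U\cap\cN_i)\le\ell^{-1}K\,\big|\cR_i(U^{R_{im}})\big|\qquad\text{for every measurable $U$ and every $i\ge2$}.
\]
\end{lem}
\begin{proof}
Let $\cR_i$ minimize $\mu(\cN_i[\cR])-\ell^{-1}K|\cR|$ among the compact, possibly empty, subsets of $\cR_{i-1}$. A minimizer exists because the functional is lower semicontinuous under Hausdorff convergence. Comparison with $\cR_{i-1}$ gives
\[
\ell^{-1}K|\cR_{i-1}\setminus\cR_i|\le\mu(\cN_{i-1})-\mu(\cN_i),
\]
and the right-hand sides add up to at most $K$. For the second claim, compare with the compact set $\cR=\cR_i\setminus\cR_i(U^{R_{im}})$, for which $\cN_i[\cR]\subset\cN_i\setminus U$.
\end{proof}

\paragraph{The direction of the gradient.} At most scales, the direction of $\nabla b$ varies slowly in space. It also varies slowly in time, provided we first remove oscillations whose integral along trajectories is tiny.

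\begin{lem}\label{lem-polar}
Let $F$ be a norm on $2\times2$ matrices with $|M|\le F(M)\lesssim|M|$, and let $\mathcal K$ be the dual unit ball. Let $\eta'\in\{0,\eta\}$. Consider at most $n$ scales $s_j\le\eta$ with $s_{j+1}\le\eta s_j$. There are $\mathcal K$-valued fields $Q_j$ and smooth matrix fields $Z_j$, with $|Z_j|\le\eta'$, such that
\[
P_j=Q_j*\varphi_{s_j},\qquad M_j=\nabla b*\varphi_{s_{j+1}}-D_tZ_j,\qquad \cX_j=F(M_j)-P_j:M_j\ge0
\]
satisfy $\|M_j\|_{L^1}\lesssim K$ and $\sum_j\iint\cX_j\lesssim K$. If $\eta'=\eta$, then $D_tQ_j$ is a measure of mass $\lesssim K/\eta$.
\end{lem}
\begin{proof}
Let $E(s)=\inf_Z\iint F(\nabla b*\varphi_s-D_tZ)$, where $Z\in C_c^\infty((0,1)\times\T^2)$ and $|Z|\le\eta'$. Then $0\le E(s)\lesssim K$. The $\mathcal K$-valued fields form a convex, weak-$*$ compact set. By the minimax theorem \cite{Sion}, one of them, $Q_j$, satisfies
\begin{equation}\label{eq-minimax}
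\iint Q_j:(\nabla b*\varphi_{s_j}-D_tZ)\ge E(s_j)\qquad\text{for all admissible }Z .
\end{equation}
In particular $|\iint Q_j:D_tZ|\lesssim K$ for all such $Z$, which is the bound on $D_tQ_j$.

Choose $Z_j$ so that $\iint F(M_j)\le E(s_{j+1})+\eta$. The commutator
\[
\big((D_tZ_j)*\varphi_{s_j}-D_t(Z_j*\varphi_{s_j})\big)(z)=\int\big(b(z')-b(z)\big)\cdot\nabla\varphi_{s_j}(z-z')\,Z_j(z')\,dz'
\]
has space-time $L^1$ norm at most $C\eta K$. So does $\nabla b*\varphi_{s_{j+1}}*\varphi_{s_j}-\nabla b*\varphi_{s_j}$. Taking $Z=Z_j*\varphi_{s_j}$ in \eqref{eq-minimax}, we see that $\iint P_j:M_j\ge E(s_j)$ up to a negligible error. Hence $\iint\cX_j\le E(s_{j+1})-E(s_j)+O(n^{-5})$, and the sum telescopes.
\end{proof}

\paragraph{Gradients on thin sets.} For a matrix $M$ let $\omega=M_{12}-M_{21}$ and $S=M_{12}+M_{21}+\mathrm i(M_{11}-M_{22})$. From now on $F$ denotes the norm
\[
F(M)=|\operatorname{tr}M|+\sum_{q\in\mathcal Q}\max\{(1+q)|\omega|,(1-q)|S|\},\qquad \mathcal Q=\{\pm(1+\ell^2)^{-k}:k\in\mathbb Z,\ 0\le k\le2\ell^{-3}\},
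\]
and $\mathcal K$ denotes its dual ball. We have $|M|\le F(M)\lesssim|M|$.

\begin{lem}\label{lem-rank}
Let $\bar u$ be smooth and divergence-free on $(0,1)\times B_{3/4}$, with $|\nabla\bar u|\le n^C$ and $\|\bar u(t,\cdot)\|_{W^{1,1}}\lesssim K$. Suppose that $\iint(F(\nabla\bar u)-P_*:\nabla\bar u)\lesssim\chi$ for a constant matrix $P_*\in\mathcal K$. Then there are orthonormal coordinates and a function $\Xi\ge0$ such that $A=\partial_2\bar u_1$, $B=\partial_1\bar u_1$, $A'=\partial_1\bar u_2$ satisfy
\begin{equation}\label{eq-shear}
|B|+a|A'|\le A/a+a\Xi\qquad\text{for every }a\ge1 .
\end{equation}
Moreover, $\iint_{\mathcal S}\Xi\lesssim\chi$ for every $\mathcal S\subset(0,1)\times B_{1/2}$ whose time slices have area at most $C/N$.
\end{lem}
\begin{proof}
Let $\overline M=\iint\nabla\bar u$, and mark its entries with bars. Choose coordinates in which $\overline\omega\ge0$ and $\overline S$ is real and nonnegative. Then $|\overline{A'}|\le\overline A$, so there are consecutive elements $q_1<q_2$ of $\mathcal Q$ with $q_1\overline A\le\overline{A'}\le q_2\overline A$.

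We have $\iint F(\nabla\bar u)-F(\overline M)\lesssim\chi$. By convexity, the same holds for each summand of $F$. Subtract from each summand a supporting linear function at $\overline M$, and use $(1+q)\omega-(1-q)\operatorname{Re}S=2(qA-A')$. The summands $q=1,-1,q_1,q_2$ show that
\[
\Xi_0=(|\omega|-\omega)+(|S|-\operatorname{Re}S)+(q_1A-A')_++(A'-q_2A)_+
\]
has integral $\lesssim\chi$. The first two terms give $|A'|\le A+\Xi_0$ and $B^2\le\Xi_0(A+\Xi_0)$. Therefore \eqref{eq-shear} holds with $\Xi=2\Xi_0+|A'|$. It remains to bound $\iint_{\mathcal S}|A'|$.

If $q_1<0<q_2$, then $|A'|\le|A|/n+\Xi_0$ and we are done. Otherwise $|A'-q_1A|\le\ell^2|q_1A|+\Xi_0$. Let $a=|q_1|^{-1/2}\le n$. Fix $t$ and consider the function
\[
f(x,y)=\big(\sgn(q_1)\,\bar u_2+\mathrm i\,\bar u_1/a\big)(t,ax,y).
\]
Its gradient is $(A/a)\mathrm{Id}+O(\ell^2|A|/a+a\ell^{-2}\Xi_0)$. Let $g$ be the product of $f$ with a cutoff that, in the original variables, equals $1$ on $B_{1/2}$ and is supported in $B_{3/4}$. Then
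\[
\bar\partial g=\sigma\,\partial g+h_1+h_2,\qquad|\sigma|\le C\ell^2,\quad|h_1|\le n^C,\quad\|h_1\|_1\lesssim\int\Xi_0(t,\cdot),\quad\|h_2\|_2\lesssim nK,
\]
where the last bound uses $W^{1,1}\hookrightarrow L^2$.

The Beurling transform $\mathcal B$ maps $\bar\partial g$ to $\partial g$, and its norm on $L^p$ is at most $C/(p-1)$ for $1<p\le2$. Hence the Neumann series of $(\mathrm{Id}-\sigma\mathcal B)^{-1}$ converges on $L^2$ and on $L^{1+\ell}$. It follows that $\nabla g=G_1+G_2$, with $\|G_2\|_2\lesssim nK$ and $\|G_1\|_{1+\ell}\lesssim\|h_1\|_{1+\ell}$. Since $|h_1|\le n^C$ and $n^\ell=e$, we have $\|h_1\|_{1+\ell}\le C\|h_1\|_1+n^{-5}$. By H\"older's inequality, the slice $\mathcal S_t$ satisfies
\[
\int_{\mathcal S_t}|A'|\lesssim\int\Xi_0(t,\cdot)+n^{-5}+nKN^{-1/2}.
\]
Integration in time concludes the proof.
\end{proof}

\section{Construction of the front}\label{sec-front}

Assume, for a contradiction, that \eqref{eq-inv} fails for every $r\in[e^{-n},1/4]$. We will use moving frames, dilations and changes of time. A dilation multiplies the strain and the measure of sets of particles by the same factor. The other two operations preserve both.

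\paragraph{A moving window.} The number of scales $R_j\ge e^{-n}$ is $\gtrsim n$. Apply Lemma \ref{lem-polar} to them, with the norm $F$ and $\eta'=\eta$. Apply it again to the scales $R_{im}$, with $\eta'=0$ and with the sum of the lengths of the rows as the norm. Call the functions from the second application $P_i'$ and $\cX_i'$. Since the sets $\cN_i$ decrease, there is an $i\ge1$ with $R_{(i+1)m}\ge e^{-n}$ and
\begin{equation}\label{eq-block}
\mu(\cN_i\setminus\cN_{i+1})+\iint\cX_i'+\sum_{j=im}^{(i+1)m-1}\iint\cX_j\lesssim m\chi .
\end{equation}

Let $r_*=R_{im+1}$, and consider the trajectories $\xi_t$ of the field $z\mapsto\fint_{B_{r_*}(z)}b$, whose flow preserves area. For large $n$, those that start at distance more than $100r_*$ from $\cR_1$ have measure at least $|\Omega|-\kappa/2$. Since \eqref{eq-inv} fails and $|\cR_1\setminus\cR_{i+1}|\le\ell$, a subset of them of measure at least $\kappa/4$ satisfies
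\[
|B_{r_*}(\xi_1)\cap X_1(\cR_{i+1})|\ge\tfrac\kappa2|B_{r_*}| .
\]
Averaged over all trajectories, the tube $\{|z-\xi_t|<100r_*\}$ carries a fraction $Cr_*^2$ of any given space-time measure. By Markov's inequality, we can choose a trajectory in this subset whose tube carries a fraction $\lesssim r_*^2$ of each measure in \eqref{eq-block}, of $\mu$, and of $\sum_j(|M_j|+\eta|D_tQ_j|)$. Here and below, $j$ ranges as in \eqref{eq-block}.

Let $t_0$ be the last time at which $\dist(\xi_t,X_t(\cR_i))\ge100r_*$. After $t_0$ the tube lies in $\cN_i$. We pass to the field
\[
u(t,z)=r_*^{-1}\big(b(t,\xi_t+r_*z)-\dot\xi_t\big),
\]
which has zero mean on $B_1$, and keep the names of the rescaled objects. Let $t_1$ be the first time at which $\mu([t_0,t_1]\times B_1)=\theta$, or $t_1=1$ if there is none. Put
\[
I=[t_0,t_1],\qquad\delta=R_{(i+1)m}/r_*,\qquad v=u*\varphi_\delta,\qquad\cR=\cR_{i+1}.
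\]
The following properties hold on $I\times B_{100}$.
\begin{itemize}
\item[(W1)] The total strain is $\lesssim K$, and $\int_I\int_{B_1}(|u|+|\nabla u|)\le C\theta$. Either $\mu(I\times B_1)=\theta$ or $|\cR(I\times B_1)|\ge\kappa$.
\item[(W2)] No particle of $\cR$ is in $B_{100}$ at time $t_0$, and $\mu(U)\lesssim K|\cR(U^\delta)|+m\chi$ for all $U\subset I\times B_{100}$.
\item[(W3)] For each component $f$ of $v$ there is a unit vector $\nu(t)$ with $\iint H_{\nu(t)}(\nabla f)\lesssim m\chi$.
\item[(W4)] $\sum_j\iint\cX_j\lesssim m\chi$ and $\sum_j\iint(|M_j|+\eta|D_tQ_j|)\lesssim mK$.
\end{itemize}
Property (W2) follows from Lemma \ref{lem-red} and \eqref{eq-block}. For (W3), note that $P_i'(t,\cdot)$ is constant on $B_{100}$ up to $C\eta^3$. Its rows have length at most one, and replacing a row $\nu$ by a unit vector in the same direction at most doubles $|\xi|-\nu\cdot\xi$.

\paragraph{Slow particles.} Consider the pairs $(z,s)$ in which $s\in[N\delta,1]$ is dyadic and $z\in s\mathbb Z^2\cap B_{20}$. There are at most $n$ values of $s$.

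\begin{lem}\label{lem-slow}
The pairs can be divided into regular and irregular ones, with $\sum_{\mathrm{irregular}}s^2\le\ell$, and there is a set $\cF$ of particles with $|\cF|\lesssim(m\chi)^2$, so that the following holds. If $(z,s)$ is regular and a particle outside $\cF$ stays in $B_{2s}(z)$ during an interval $I'\subset I$, then the length of its path is at most
\[
\ell s+C\int_{I'}\fint_{B_{20s}(z)}\big(|v|+s|\nabla v|\big).
\]
\end{lem}
\begin{proof}
Summing over the components $f$ of $v$, put
\[
e_{z,s}=s^{-2}\sum_f\int_I\min_{|\nu|=1}\int_{B_{19s}(z)}H_\nu(\nabla f*\varphi_{s/N}).
\]
We claim that $\sum_{z,s}s^2e_{z,s}\lesssim m\chi$. Fix $t$ and $f$, and let $Y=\mathbf 1_{B_{100}}\nabla f$. By convexity, $h(s)=\int_{\mathbb R^2}H_{\nu(t)}(Y*\varphi_s)$ lies between $0$ and $h(0)=\int H_{\nu(t)}(Y)$. For each $z'\in B_s(z)$, take $\nu$ in the direction of $Y*\varphi_{s/N}*\varphi_{128s}(z')$. This bounds the minimum above by
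\[
Cs^2\big(|Y*\varphi_{s/N}|*\varphi_{128s}-|Y*\varphi_{s/N}*\varphi_{128s}|\big)(z').
\]
Averaging in $z'$ and summing in $z$ gives at most $C\big(h(s/N)-h(128s)+C\|Y\|_1/N\big)$. The sum over $s$ is at most $Ch(0)\log N+Cn\|Y\|_1/N$. The claim now follows from (W1) and (W3).

Call $(z,s)$ regular if $e_{z,s}\le(\log n)^Cm\chi$, with $C$ so large that $\sum_{\mathrm{irregular}}s^2\le\ell$. For each time and component, apply \eqref{eq-monoB} to $f*\varphi_{s/N}$, with the minimizing $\nu$ as the second axis. Use a segment of length $18s$ centered within $s$ of $z$, chosen by Fubini's theorem. On $B_{2s}(z)$ we obtain
\[
|v*\varphi_{s/N}|\le C\fint_{B_{20s}(z)}(|v|+s|\nabla v|)+w_{z,s},\qquad\int_I\|w_{z,s}\|_{L^2}\le Cs^2e_{z,s},
\]
where $w_{z,s}\ge0$ is extended by zero.

Put in $\cF$ the particles along which the integral of $w_{z,s}$ exceeds $\ell s/2$ for some regular pair. By \eqref{eq-cheb}, their measure is $\lesssim\sum_{\mathrm{regular}}s^2e_{z,s}^2\lesssim(m\chi)^2$. Add those along which the integral of $\mathbf 1_{B_{30}}|u-v*\varphi_{s/N}|$ exceeds $\ell s/2$ for some $s$. Their measure is $\lesssim nK/N$, which is negligible.
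\end{proof}

By \eqref{eq-par},
\begin{equation}\label{eq-ghost}
K|\cF|+m\chi\lesssim n^{-\alpha}\theta .
\end{equation}

\paragraph{The front.} Let $c_1=10^{-7}$ and $\delta_1=N^2\delta$.

\begin{prop}\label{prop-front}
After a rotation, there are a function $\gamma:I\times\mathbb R\to[\frac35,10]$, nonincreasing in $t$ and $c_1^{-1}$-Lipschitz in $x$, and a set $\cE\subset[-\frac18,\frac18]\times[9,10]$ with $|\cE|\ge\frac1{10}$, with the following properties. Let $\Gamma_t$ be the graph of $\gamma(t,\cdot)$.
\begin{itemize}
\item[(i)] No particle of $\cR\setminus\cF$ ever lies in $\{\frac35<y<\gamma(t,x)\}$.
\item[(ii)] $\displaystyle\int_I\int_{-1/4}^{1/4}\Big(\sup_{0<y<\gamma}|u|+\int_0^\gamma|\nabla u|\,dy\Big)dx\,dt\le C\theta$.
\item[(iii)] For every measurable $\cE'\subset\cE$, the set of $(t,z)$ such that $z$ is within $3\delta_1$ of both $\cE'$ and $\Gamma_t$ has strain at least $\ell|\cE'|/2$.
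\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: many segments are strained.} Suppose that $\int_I\int|\nabla v|\le6\ell$ both on a segment $\{x\}\times[-9,9]$ and on a segment $[-9,9]\times\{y\}$, with $|x|,|y|\le\frac18$. At each time, \eqref{eq-cone} with $\Theta=2$ applies to $\nu(t)$, possibly after exchanging the axes. Then \eqref{eq-monoA}, (W1) and (W3) give $\int_I\int_{B_{1.3}}(|v|+|\nabla v|)\le C\ell$.

All pairs with $s=2^{-8}$ are regular. By Lemma \ref{lem-slow}, a particle outside $\cF$ that visits $B_{1.1}$ moves by at most $C\ell$ during $I$, so it is not in $\cR$. By (W2) and \eqref{eq-ghost}, both alternatives in (W1) then fail. Hence no such pair of segments exists. After a rotation by a multiple of $\pi/2$, there is therefore a set $E\subset[-\frac18,\frac18]$ with $|E|\ge\frac18$ and
\[
\int_I\int_0^9|\nabla v(t,x,y)|\,dy\,dt>3\ell\qquad\text{for }x\in E .
\]
For $x\in E$, solve
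\begin{equation}\label{eq-ode}
\partial_tg(t,x)=-\frac{V(t,x)}\ell,\qquad g(t_0,x)=11,\qquad V(t,x)=|v(t,x,0)|+\int_0^{g(t,x)}|\nabla v(t,x,y)|\,dy,
\end{equation}
until $g=9$. This happens before $t_1$. For $p=(x,y)\in E\times[9,10]$, let $T(p)$ be the first time at which $g(\cdot,x)=y$.

\emph{Step 2: the velocity below $g$.} Let $\mathcal C=[-\frac14,\frac14]\times[0,12]$, and let $f$ be a component of $v$. Consider first the times at which $|\nu_2|\le|\nu_1|/104$. Use \eqref{eq-cone} with the axes exchanged and $\Theta=1/52$. Apply \eqref{eq-monoA} with the segments $[-\frac34,\frac34]\times\{y\}$, and average over $|y|\le\frac12$. By (W1) and (W3), these times contribute at most $C\theta$ to $\int_I\int_{\mathcal C}|\nabla f|$. At all other times, use \eqref{eq-cone} with $\Theta=208$. We obtain $g_0\ge0$, supported in $I\times\mathcal C$, with $\iint g_0\le C\theta$ and
\[
|\partial_1f|\le\pm208\,\partial_2f+g_0\qquad\text{on }\mathcal C .
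\]
The sign depends only on $t$ and $f$. Consequently, if $x\in E$ and $[y'-624s,y'+624s]\subset[0,g(t,x)]$, then \eqref{eq-monoA} gives
\begin{equation}\label{eq-speed}
\fint_{B_s(x,y')}\big(|v|+s|\nabla v|\big)\le CV(t,x)+\frac Cs\int_{B_{625s}(x,y')}g_0 .
\end{equation}

Call $p\in E\times[9,10]$ \emph{good} if the Hardy--Littlewood maximal function of $\int_Ig_0\,dt$ is at most $\ell$ at $p$, and no irregular pair satisfies $|z-p|\le3s/c_1$. The points that are not good have measure at most $C\theta/\ell+C\ell$.

\emph{Step 3: cones free of red particles.} Let $p=(x,y)$ be good and let $t\le T(p)$. Suppose that, at time $t$, a particle outside $\cF$ is at a point $q$ with
\begin{equation}\label{eq-redcone}
\tfrac12\le q_2\le y-\delta_1,\qquad|q_1-x|\le c_1(y-q_2).
\end{equation}
We claim that this particle is not in $\cR$.

Put $d_k=2^k(g(t,x)-q_2)$. Going backward in time, cut $[t_0,t]$ into finitely many intervals $I_0,I_1,\dots$ such that $d_k\le g(\cdot,x)-q_2\le2d_k$ on $I_k$. By \eqref{eq-ode}, $\int_{I_k}V\le\ell d_k$. Choose a dyadic $s_k\in[c_1d_k,2c_1d_k)$, and let $z_k\in s_k\mathbb Z^2$ be a grid point closest to $q$. Since $|p-q|\le2d_0$, the pair $(z_k,s_k)$ is regular.

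We have $B_{20s_k}(z_k)\subset B_{22s_k}(x,q_2)$, and \eqref{eq-speed} applies to the larger disc throughout $I_k$. As $p$ is good, the time integral of its right-hand side is at most $C\ell s_k$. By Lemma \ref{lem-slow}, the particle moves by at most $C\ell s_k$ during $I_k$, as long as it stays in $B_{2s_k}(z_k)$. Since $\sum_{k'\le k}C\ell s_{k'}<s_k$, induction and continuity show that it does stay there. It is thus in $B_{100}$ at time $t_0$, and the claim follows from (W2).

\emph{Step 4: definition of $\gamma$.} Set
\[
\gamma(t,x')=\max\Big\{\tfrac35,\ \sup\big\{y-2\delta_1-|x'-x|/c_1:\ (x,y)\text{ is good},\ T(x,y)\ge t\big\}\Big\},
\]
and let $U=\{\frac35<y<\gamma\}$. Every point of $U^{2\delta}$ satisfies \eqref{eq-redcone} for some good $p$ with $T(p)\ge t$. This proves (i). By (W2) and \eqref{eq-ghost}, it also gives $\mu(U^\delta)\le\theta$. Together with (W1), this proves (ii), both for $u$ and for $v$.

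Let $V_*=|v(t,x,0)|+\int_0^{\min\{g,\gamma\}}|\nabla v|\,dy$, so that $\iint V_*\le C\theta$. Let $\cE$ consist of the good points $p=(x,y)$ such that $V_*<V/2$ at $(T(p),x)$. Under the change of variables $y=g(t,x)$ we have $\ell\,|dy|=V\,dt$. Hence the good points outside $\cE$ have measure at most $C\theta/\ell$, and $|\cE|\ge\frac1{10}$.

For $p\in\cE$ we have $y-2\delta_1\le\gamma(T(p),x)<y$. The same change of variables gives
\[
\ell|\cE'|\le2\iint\mathbf 1_{\{t=T(x,y)\text{ for some }(x,y)\in\cE'\}}\int_{\gamma(t,x)}^{g(t,x)}|\nabla v|\,dy'\,dx\,dt .
\]
Since $|\nabla v|\le|\nabla u|*\varphi_\delta$, this proves (iii).
\end{proof}

\paragraph{A cell crossed by the front.} We now restrict to one scale and one small disc.

\begin{prop}\label{prop-cell}
After a translation, a dilation and a change of time, and after replacing $\cR$ and $\cE$ by subsets, the following hold on $(0,1)\times B_1$.
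\begin{itemize}
\item[(C1)] $\|u(t,\cdot)\|_{W^{1,1}(B_1)}\lesssim K$ for every $t$.
\item[(C2)] $\iint_{\{y<\gamma\}}(|u|+|\nabla u|)\lesssim\theta$ and $\mu(\{\dist(\cdot,\Gamma_t)\ge N^{-4}\})\lesssim K/m$.
\item[(C3)] No particle of $\cR$ lies in $B_1$ at time $0$, or in $B_1\cap\{y<\gamma\}$ at any time. For every $U\subset(0,1)\times B_1$ we have $\mu(U)\lesssim K|\cR(U^\lambda)|+\theta$.
\item[(C4)] $\cE\subset B_\ell$ and $|\cE|\gtrsim1$. For measurable $\cE'\subset\cE$, the set of $(t,z)$ with $z$ within $\lambda$ of both $\cE'$ and $\Gamma_t$ has strain at least $\ell|\cE'|/2$.
\item[(C5)] $\nabla u*\varphi_\eta=M+D_tZ$, where $|Z|\le\eta$ and $\iint(F(M)-P_*:M)\lesssim\chi$ for a constant $P_*\in\mathcal K$.
\end{itemize}
\end{prop}
\begin{proof}
All integrals in this proof are restricted to $I\times\mathcal C$. For $im+2\le j\le(i+1)m-2$ put $s=R_j/r_*$ and $\varrho=\eta^2s$. The layers $\{N^{-4}\varrho\le\dist(\cdot,\Gamma_t)\le2\varrho\}$ are disjoint for different $j$. By (W1) and (W4), we can fix $j$ so that its layer has strain $\lesssim K/m$ and
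\[
\iint\cX_j\lesssim\chi,\qquad\iint(|M_j|+\eta|D_tQ_j|)\lesssim K .
\]
Integrating along vertical lines, and using (W1) and Proposition \ref{prop-front}(ii), we also have, for all $h>0$,
\begin{equation}\label{eq-slab}
\iint_{\{\dist(\cdot,\Gamma_t)\le h\}}|u|\lesssim hK,\qquad\iint_{\{\dist(\cdot,\Gamma_t)\le h,\ y<\gamma\}}|u|\lesssim h\theta .
\end{equation}

Tile the plane by squares of side $\ell\varrho$, and consider the centers $z$ of those in which $\cE$ has density at least $\frac1{10}$. There are $\gtrsim\varrho^{-2}$ of them. The times at which $\Gamma_t$ meets $B_\varrho(z)$ form an interval $I_z$, and we call $I_z\times B_\varrho(z)$ a cell. The cells split into $\lesssim1$ families of disjoint cells. Besides the integrals above, we need to control two more quantities.

The first is the variation of $P_j$. In the present variables,
\[
\partial_tP_j=(D_tQ_j)*\varphi_s-\diver(uQ_j)*\varphi_s .
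\]
At any time $t$, a disc of radius $s$ contains $\lesssim s/\varrho$ centers with $t\in I_z$, because $\Gamma_t$ is a Lipschitz graph. With \eqref{eq-slab}, this gives
\[
\sum_z\varrho^2\operatorname{Var}_{I_z}P_j(\cdot,z)\lesssim\frac\varrho s\Big(\frac K\eta+K\Big)\lesssim\eta K .
\]
The spatial oscillation of $P_j$ on a cell is $\lesssim\eta^2$.

For the second, write (W2) as $\mu(U)\le K'|\cR(U^\delta)|+\chi'$, with $K'\lesssim K$ and $\chi'\lesssim m\chi$. Let $d_z\ge0$ be the supremum of $\mu(U)-K'|(\cR\setminus\cF)(U^\delta)|$ over the subsets $U$ of the cell. The strain is additive on disjoint sets, while the measure of the visiting particles is subadditive. Hence $\sum_zd_z\lesssim K|\cF|+m\chi\lesssim\theta$.

By Markov's inequality, we can choose a cell in which each of the integrals and summands above is $\lesssim\varrho^2$ times the bound for its total. Dilate it to $B_1$. Then $\iint(|u|+|\nabla u|)\lesssim K$, and a change of time gives (C1). Property (C2) holds by the choice of the cell.

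Replace $\cR$ by $\cR\setminus\cF$. Before $I_z$, the disc lies below the graph, so (C3) follows from Proposition \ref{prop-front}(i), (W2) and the bound on $d_z$. Restricting $\cE$ to the central square gives (C4), since $3\delta_1/\varrho\le\lambda$. Finally, $P_j$ differs on the cell by $\lesssim\eta K$ from a constant $P_*\in\mathcal K$, and $\iint|M_j|\lesssim K$. This gives (C5).
\end{proof}

\section{Estimates and proof of the invasion theorem}\label{sec-est}

It remains to show that (C1)--(C5) are incompatible.

\paragraph{The averaged field.} Extend $u$ by zero for $t\notin(0,1)$. Let $\bar u$ be the mollification of $u*\varphi_\lambda$ in time, at scale $\lambda^6$, and put $\bar\mu=|\nabla\bar u|\,dx\,dt$. We work in $B_{3/4}$, where (C1) bounds $u*\varphi_\lambda$ and its gradient pointwise by $\lesssim K\lambda^{-2}$.

Multiply the identity in (C5) by $\mathbf 1_{(0,1)}(t)$ and apply the same two mollifiers. Since $D_tZ=\partial_tZ+\diver(uZ)$ and $|Z|\le\eta=\lambda^{10}$, this term contributes $O(\lambda^3)$, boundary terms included. Removing $\varphi_\eta$ also costs $O(\lambda^3)$. By Jensen's inequality, $\iint(F(\nabla\bar u)-P_*:\nabla\bar u)\lesssim\chi$, so Lemma \ref{lem-rank} applies.

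The coordinates of that lemma need not be those in which $\Gamma_t$ is a graph. However, the region below $\Gamma_t$ is a Lipschitz subgraph with respect to every direction within an angle $c_1/4$ of the old vertical. One such direction makes an angle at least $c_1/8$ with the first axis of the lemma, and we take it as the second axis. Relative to the coordinates of the lemma, this is a bounded upper triangular change of variables, which we normalize to have determinant one. It replaces $A'$, $B$, $A$ by
\[
O(|A'|),\qquad B+O(|A'|),\qquad c'A+O(|B|+|A'|),
\]
with $c\le c'\le C$. Using \eqref{eq-shear} with $Ca$ in place of $a$, we see that \eqref{eq-shear} persists once $\Xi$ is multiplied by a constant.

After a further bounded dilation, the image of $B_{1/2}$ contains $[-5,5]^2$, and $\cE\subset[-\frac12,\frac12]^2$. We again write the front as $y=\gamma(t,x)$, with $\gamma$ nonincreasing in $t$ and $C$-Lipschitz in $x$. Properties (C1)--(C4) hold up to constant factors. Inside $[-5,5]^2$,
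\begin{equation}\label{eq-Xi}
\iint_{\mathcal S}\Xi\lesssim\chi,\qquad\text{where }\mathcal S=\{|y-\gamma|\le1/N\}.
\end{equation}

We record two ways to compare $u$ with $\bar u$. First, let $U\subset(0,1)\times[-4,4]^2$ be such that $\{t:(t,z)\in U\}$ is an interval for each $z$. Enlarging these intervals by $\lambda^6$ shows that
\begin{equation}\label{eq-transfer}
\bar\mu(U)\le C\mu(U^{C\lambda})+\lambda,
\end{equation}
and the same holds for $|\bar u|$ and $|u|$. Therefore, by (C2), the speed below the front
\[
V_-(t,x)=\sup\{|\bar u(t,x,y)|:\ |y|\le3,\ y<\gamma(t,x)-N\lambda\},\qquad\sup\emptyset=0,
\]
satisfies
\begin{equation}\label{eq-drift}
\int_0^1\int_{-3}^3V_-\,dx\,dt\lesssim\theta .
\end{equation}
Second, let $\zeta=\int_{-\infty}^t(u*\varphi_\lambda-\bar u)$, so that $|\zeta|+|\nabla\zeta|\le\lambda$. Along a particle $X_t$ in $[-5,5]^2$, the curve $Y_t=X_t-\zeta(t,X_t)$ satisfies
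\begin{equation}\label{eq-traj}
|Y_t-X_t|\le\lambda,\qquad\dot Y_t=(\bar u+\mathrm{err})(t,X_t),\qquad\iint|\mathrm{err}|\lesssim K\lambda,
\end{equation}
where $\mathrm{err}=u-u*\varphi_\lambda-u\cdot\nabla\zeta$. For $a\ge1$ we write $|w|_a=|w_1|/a+|w_2|$. By \eqref{eq-shear},
\begin{equation}\label{eq-vert}
|\partial_2\bar u|_a\le2|A|/a+a\Xi,\qquad|\nabla\bar u|\le C(|A|+\Xi).
\end{equation}

\paragraph{Estimate on the flux toward the front.} This is where we use the bound $K/m$ in (C2).

\begin{lem}\label{lem-flux}
$\bar\mu\big(\{(t,x,y):|x|,|y|\le1,\ |y-\gamma|\le N^{-3}\}\big)\lesssim K\theta$.
\end{lem}
\begin{proof}
Let $h=N^{-3}$, $r=N^{-2}$ and $a=\theta/\chi\in[1,n]$. Put $G_t=\{y<\gamma+h\}$ and
\[
\Phi=\big(a^{-1}|\nabla\bar u|\,\mathbf 1_{G_t^c}+a\Xi\big)\mathbf 1_{\mathcal S}.
\]
By (C2), \eqref{eq-Xi}, \eqref{eq-transfer} and \eqref{eq-par}, the integral of $\Phi$ over $(0,1)\times[-3,3]^2$ is $\lesssim K/(ma)+a\chi\lesssim\theta$.

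Let $\psi$ be a product of two even one-dimensional mollifiers, positive on $(-ar,ar)$ and on $(-r,r)$ respectively, and zero elsewhere. The function $W=\psi*\mathbf 1_{G_t}$ is nonincreasing in $t$, and $\nabla W$ vanishes outside the strip $\{|y-\gamma|\le Car\}$.

\emph{Step 1: the normal velocity.} We claim that
\begin{equation}\label{eq-flux}
\int_0^1\int_{[-2,2]^2\cap\{y\ge\gamma\}}|\bar u\cdot\nabla W|\lesssim\theta .
\end{equation}
By (C1), the integral of $|\bar u|$ over a strip $\{|y-\gamma|\le h'\}$ is $\lesssim h'K$. The points with $|y-\gamma|\le h$ therefore contribute $\lesssim hK/r$, which is negligible. For $p\notin G_t$, since $\bar u$ is divergence-free,
\[
\bar u(p)\cdot\nabla W(p)=\int_{G_t}\bar u(q)\cdot\nabla\psi(p-q)\,dq-\int_{G_t^c}\big(\bar u(p)-\bar u(q)\big)\cdot\nabla\psi(p-q)\,dq .
\]
In the first integral, the part with $|q_2-\gamma|\le h$ is again negligible in $L^1$. The rest is a boundary integral over the graph of $\gamma-h$. Its $L^1$ norm is $\lesssim\theta$ by \eqref{eq-drift}.

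For the second integral, join $p$ to $q$ by going up to a height $y'\in[p_2+3r,p_2+5r]$, moving horizontally, and going down. Average over $y'$. The vertical segments lie in $G_t^c$, where $|\partial_2\bar u|_a\le2\Phi$. The horizontal segments fill part of the rectangle $\Pi=p+[-ar,ar]\times[3r,5r]$, which may meet the front. However, the vertical segment above $p$ does not. So \eqref{eq-monoA}, applied to $\bar u_1$ by means of \eqref{eq-shear}, gives
\[
\fint_\Pi\big(|B|+a|A'|\big)\le\fint_\Pi\Big(\frac{|A|}a+a\Xi\Big)\le\frac Cr\int_{p_2}^{p_2+7r}\Phi(p_1,y)\,dy+C\fint_{3\Pi}\Phi .
\]
Since $|w\cdot\nabla\psi|\le C|w|_a/(ar^3)$, the second integral is at most
\[
\frac Cr\int_{p_2}^{p_2+7r}\Phi(p_1,y)\,dy+C\fint_{p+[-3ar,3ar]\times[-7r,7r]}\Phi .
\]
Integrating over the strip $\{|y-\gamma|\le Car\}$ and over time proves \eqref{eq-flux}.

\emph{Step 2: the points where $W$ is not small.} Let $c_0=\frac12\int_{\{y>r/2\}}\psi$, a positive constant. Let $\vartheta$ be a cutoff equal to $1$ on $[-\frac32,\frac32]^2$ and supported in $(-2,2)^2$. Along a particle of $\cR$, the quantity $(\vartheta W)(t,Y_t)$ starts from $0$, by (C3). Since $W$ is nonincreasing in time, this quantity never exceeds $\int|\nabla(\vartheta W)(t,Y_t)\cdot\dot Y_t|\,dt$.

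Integrate this bound over $\cR$. These particles stay in $\{y\ge\gamma\}$, so the main term is bounded by \eqref{eq-flux}. The term containing $\nabla\vartheta$ is $\lesssim arK$, and the errors from \eqref{eq-traj} are $\lesssim K\lambda/r^2$. Both are negligible.

Let $U$ be the part of the set in the statement on which $W\ge c_0$. On $U^{C\lambda}$ we have $\vartheta W\ge c_0/2$, so $|\cR(U^{C\lambda})|\lesssim\theta$. The time sections of $U$ are intervals, because $\gamma$ and $W$ are monotone in $t$. By \eqref{eq-transfer} and (C3), $\bar\mu(U)\lesssim K\theta$.

\emph{Step 3: the remaining points.} Suppose $W(t,p)<c_0$. Then, for a set of $x'\in[p_1-ar,p_1+ar]$ of measure at least $car$, the segment $\{x'\}\times[p_2-\frac r2,p_2+\frac r2]$ lies in $G_t^c$. Apply \eqref{eq-monoA} to $\bar u_1$ with these segments, using \eqref{eq-shear} with $12a$, and average in $x'$. With \eqref{eq-vert} we obtain
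\[
\int_{\Pi'}|\nabla\bar u|\le Ca\int_{7\Pi'}\Phi,\qquad\text{where }\Pi'=p+[-ar,ar]\times[-\tfrac r6,\tfrac r6].
\]
At each time, cover the remaining points by such rectangles so that the rectangles $7\Pi'$ have bounded overlap. Their total contribution is $\lesssim a\theta\le K\theta$.
\end{proof}

\paragraph{Estimate on a weakly strained front.} Once the strain is below $K\theta$, the bound improves itself. For $r_k=N^{-3-k}$ and $\cE_k\subset\cE$, put
\[
U_k=\{(t,x,y):\ \dist((x,y),\cE_k)\le r_k,\ |y-\gamma(t,x)|\le r_k\}.
\]

\begin{lem}\label{lem-improve}
Let $0\le k\le k_*$ and $1\le L\le K\theta$. Suppose that $|\cE_k|\gtrsim1$ and $\bar\mu(U_k)\lesssim L$. Then there is $\cE_{k+1}\subset\cE_k$ with $|\cE_{k+1}|\ge|\cE_k|/2$ and
\[
\mu(U_{k+1})+\bar\mu(U_{k+1})\lesssim n^{-2\alpha}L .
\]
\end{lem}
\begin{proof}
Fix a constant $D\ge20$ that is large compared with the Lipschitz constant of $\gamma$. Let $a=2^J$ be comparable to $L(\log n)^C$, with $C$ to be chosen. By \eqref{eq-par}, $a\chi\lesssim n^{-2\alpha}$. For $0\le j\le J$ put
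\[
s_j=2^jDr_{k+1},\qquad d=s_J,\qquad a_j=d/s_j .
\]
For each $j$, tile the plane by rectangles $Q$ of width $d$ and height $s_j$. We use only those that meet $[-1,1]^2$.

\emph{Step 1: exceptional particles.} Let $M_Q(t)$ be the least value of $\max|\bar u|_{a_j}$ on a vertical segment of length $12s_j$ centered on the horizontal midline of $Q$. Rescale $Q$ to a square. By \eqref{eq-shear} with $2a_j$, the functions $\bar u_1/a_j\pm\bar u_2$ satisfy the hypothesis of Lemma \ref{lem-mono}, with $g=Cs_ja_j\Xi$. Thus \eqref{eq-monoB} gives
\[
|\bar u|_{a_j}\le CM_Q(t)+w_Q\quad\text{on }3Q,\qquad\|w_Q(t,\cdot)\|_{L^2}\le Cs_ja_j|Q|^{-1/2}\int_{13Q}\Xi .
\]
Extend $w_Q\ge0$ by zero outside $3Q$. We will use it only at times when $13Q\subset\mathcal S_t$, and we set it to zero at all other times.

Let $e_Q=|Q|^{-1}\int_0^1\int_{13Q}\Xi\,\mathbf 1_{\mathcal S}$. Since $J\le C\log n$, \eqref{eq-Xi} gives $\sum_j\sum_Qe_Q|Q|\lesssim\chi$. Call $Q$ regular if $e_Q\le(\log n)^C\chi$, with $C$ so large that the other rectangles have total area at most $|\cE_k|/6$.

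Call a particle exceptional if the integral of $w_Q$ along it exceeds $\ell^2s_j$ for some regular $Q$, or if the integral of $|\mathrm{err}|$ exceeds $\ell^2s_0$. By \eqref{eq-cheb}, the exceptional particles have measure
\begin{equation}\label{eq-exc}
\lesssim\sum_{Q\ \mathrm{regular}}a^2e_Q^2|Q|+K\lambda/s_0\lesssim(L\chi)^2 .
\end{equation}

\emph{Step 2: choice of $\cE_{k+1}$.} For $p=(x,y)$ let $I_j(p)=\{t:|\gamma(t,x)-y|\le Ds_j\}$. Let $\cE_{k+1}$ consist of the points $p\in\cE_k$ that lie only in regular rectangles and satisfy
\begin{equation}\label{eq-good}
\int_{I_j(p)}V_-(t,x)\,dt\le\ell^2s_j\quad\text{for all }j,\qquad\int_{I_0(p)}\int_{|y'-y|\le2Ds_0}|\partial_2\bar u(t,x,y')|_a\,dy'\,dt\le\ell^2s_0 .
\end{equation}
By Fubini's theorem and \eqref{eq-drift}, the first condition fails on a set of measure $\lesssim\theta$. The second involves only points of $U_k$, so by \eqref{eq-vert} it fails on a set of measure $\lesssim L/a+a\chi$. If the power of $\log n$ in the definition of $a$ is large enough, then $|\cE_{k+1}|\ge|\cE_k|/2$.

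\emph{Step 3: going backward in time.} Let a nonexceptional particle visit $U_{k+1}^{C\lambda}$ at time $t$. It is then within $2r_{k+1}\le s_0/10$ of some $p=(x,y)\in\cE_{k+1}$, and $|\gamma(t,x)-y|\le s_0$. Let $Q_j$ be the rectangle of height $s_j$ that contains $p$. Put $\tau_{-1}=t$ and
\[
\tau_j=\sup\{t':\gamma(t',x)\ge y+Ds_j\},\qquad\sup\emptyset=0 .
\]
The interval $(\tau_j,\tau_{j-1})$ is contained in $I_j(p)$, and during it $13Q_j$ lies in $\mathcal S$.

We bound $M_{Q_j}$ on this interval by using the segment with abscissa $x$. For $j\ge1$ we have $\gamma\ge y+Ds_j/2$, so the segment lies below $\gamma-N\lambda$ and $M_{Q_j}\le2V_-$. For $j=0$, we integrate $\partial_2\bar u$ upward from the height $y-2Ds_0$, which is below $\gamma-N\lambda$. In both cases \eqref{eq-good} gives $\int_{\tau_j}^{\tau_{j-1}}M_{Q_j}\le C\ell^2s_j$.

By \eqref{eq-traj}, as long as the particle stays in $3Q_j$, it moves during this interval by at most $C\ell^2d$ horizontally and $C\ell^2s_j$ vertically. Up to step $j$, these displacements add up to at most $C\ell d$ and $C\ell^2s_j$. By induction and continuity, the particle does stay in $3Q_j$. In particular, it is within $2d$ of $p$ at time $\tau_J$.

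If $\tau_J=0$, the particle starts in the cell. Otherwise $\gamma(\cdot,x)\ge y+Dd$ just before $\tau_J$, and the particle is then below the front. In both cases, (C3) shows that it is not in $\cR$.

Thus $\cR(U_{k+1}^{C\lambda})$ consists of exceptional particles. By (C3), \eqref{eq-transfer}, \eqref{eq-exc} and \eqref{eq-par},
\[
\mu(U_{k+1})+\bar\mu(U_{k+1})\lesssim K(L\chi)^2+\theta\le2n^{-2\alpha}L .\qedhere
\]
\end{proof}

\paragraph{Conclusion.}
\begin{proof}[Proof of Theorem \ref{thm_inv}]
If the theorem fails for a large $n$, Section \ref{sec-front} produces a cell satisfying (C1)--(C5). Let $\cE_0=\cE$ and $L_k=\max\{1,n^{-2k\alpha}K\theta\}$. Lemma \ref{lem-flux} gives $\bar\mu(U_0)\lesssim L_0$. Applying Lemma \ref{lem-improve} repeatedly, we get $\bar\mu(U_k)\lesssim L_k$ and $|\cE_k|\gtrsim1$ for all $k\le k_*$. The number of steps depends only on $\beta$, so the implicit powers of $\log n$ stay bounded.

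Since $L_{k_*}=1$, one more application gives $\mu(U_{k_*+1})\lesssim n^{-2\alpha}$. On the other hand, $C\lambda\le r_{k_*+1}$, so (C4) gives
\[
\mu(U_{k_*+1})\ge c\,\ell\,|\cE_{k_*+1}|\gtrsim1 .
\]
For large $n$ the two bounds contradict each other.
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Alb} G. Alberti, Rank one property for derivatives of functions with bounded variation, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 123 (1993).
\bibitem{ACM} G. Alberti, G. Crippa, A. L. Mazzucato, Exponential self-similar mixing by incompressible flows, \emph{J. Amer. Math. Soc.} 32 (2019).
\bibitem{Amb} L. Ambrosio, Transport equation and Cauchy problem for $BV$ vector fields, \emph{Invent. Math.} 158 (2004).
\bibitem{Boj} B. Bojarski, Generalized solutions of a system of differential equations of first order and of elliptic type with discontinuous coefficients, \emph{Mat. Sb.} 43 (1957).
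\bibitem{BRC} A. Bou-Rabee, W. Cooperman, Superexponential mixing with shears and rotations, arXiv:2612.03858.
\bibitem{Bre} A. Bressan, A lemma and a conjecture on the cost of rearrangements, \emph{Rend. Sem. Mat. Univ. Padova} 110 (2003).
\bibitem{BCDL} E. Bru\`e, M. Colombo, C. De Lellis, Positive solutions of transport equations and classical nonuniqueness of characteristic curves, \emph{Arch. Ration. Mech. Anal.} 240 (2021).
\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar, Sharp nonuniqueness in the transport equation with Sobolev velocity field, \emph{J. Eur. Math. Soc.} (2026), arXiv:2405.01670.
\bibitem{CCK} M. Colombo, R. Colombo, A. Kumar, A convex integration scheme for the continuity equation past the Sobolev embedding threshold, arXiv preprint (2025).
\bibitem{CS} R. Colombo, M. Sorella, On the optimal uniqueness of signed solutions for the continuity equation with Sobolev velocity fields, arXiv:2612.02149.
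\bibitem{Coo} W. Cooperman, Exponential mixing by shear flows, \emph{SIAM J. Math. Anal.} 55 (2023).
\bibitem{CDL} G. Crippa, C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow, \emph{J. Reine Angew. Math.} 616 (2008).
\bibitem{DPR} G. De Philippis, F. Rindler, On the structure of $\mathcal A$-free measures and applications, \emph{Ann. of Math.} 184 (2016).
\bibitem{DL} R. J. DiPerna, P.-L. Lions, Ordinary differential equations, transport theory and Sobolev spaces, \emph{Invent. Math.} 98 (1989).
\bibitem{HSSS} M. Had\v zi\'c, A. Seeger, C. K. Smart, B. Street, Singular integrals and a problem on mixing flows, \emph{Ann. Inst. H. Poincar\'e C} 35 (2018).
\bibitem{Huy} L. Huysmans, The sharp well-posedness threshold for transport and applications to fluid equations, arXiv:2612.05928.
\bibitem{HS} L. Huysmans, A. R. Said, Mixing estimates for passive scalar transport by $BV$ vector fields, arXiv:2504.03023.
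\bibitem{IKX} G. Iyer, A. Kiselev, X. Xu, Lower bounds on the mix norm of passive scalars advected by incompressible enstrophy-constrained flows, \emph{Nonlinearity} 27 (2014).
\bibitem{MoSa} S. Modena, G. Sattig, Convex integration solutions to the transport equation with full dimensional concentration, \emph{Ann. Inst. H. Poincar\'e C} 37 (2020).
\bibitem{MoSz} S. Modena, L. Sz\'ekelyhidi, Jr., Non-uniqueness for the transport equation with Sobolev vector fields, \emph{Ann. PDE} 4 (2018).
\bibitem{Seis} C. Seis, Maximal mixing by incompressible fluid flows, \emph{Nonlinearity} 26 (2013).
\bibitem{Sion} M. Sion, On general minimax theorems, \emph{Pacific J. Math.} 8 (1958).
\bibitem{YZ} Y. Yao, A. Zlato\v s, Mixing and un-mixing by incompressible flows, \emph{J. Eur. Math. Soc.} 19 (2017).
\end{thebibliography}

\end{document}
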